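\documentclass[12pt]{article}
\usepackage{theorem,amssymb,amsmath}
\theorembodyfont{\rmfamily}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{pf}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{\bf\normalsize OFF-DIAGONAL VAN DER WAERDEN NUMBERS\\ AND THE LARGEST PROGRESSION-FREE SETS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $w(k,m)$ be the two-color van der Waerden number, and let $r_m(N)$ be the largest size of a subset of $\{1,\dots,N\}$ with no $m$-term arithmetic progression. We prove that, for every $m\ge3$, the least $k$ with $w(k,m)>N$ equals $N/r_m(N)$ up to a factor of $\exp((\log N)^{4/9+o(1)})$. This factor is negligible on the scale of Behrend's construction. It follows that the bound $w(k,3)\le k^{O(\log k)}$ suggested by Green holds if and only if Behrend's lower bound for $r_3(N)$ has the correct shape. It also follows that every Behrend-type lower bound transfers to $w(k,3)$ with no loss in the leading constant. In particular, $w(k,3)\ge k^{0.1471\log_2k}$ for large $k$. We obtain corresponding statements for the multicolor van der Waerden numbers and four related functions.
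\end{abstract}

\section{Introduction}

Arithmetic progressions can be forced by coloring or by density. On the coloring side, van der Waerden's theorem [18] provides a least integer $w(k,m)$ such that each red-blue coloring of $[1,w(k,m)]$ has a red $k$-term progression or a blue $m$-term progression. On the density side, one studies $r_m(N)$, the largest size of a subset of $[1,N]=\{1,\dots,N\}$ with no $m$-term progression.

In one direction the two problems are trivially linked. If there is no red $k$-term progression, then any $k$ consecutive integers include a blue one. Hence
\begin{equation}\label{trivial}
w(k,m)>N\quad\Longrightarrow\quad r_m(N)\ge\lfloor N/k\rfloor .
\end{equation}
The best upper bound for $w(k,3)$ comes from (\ref{trivial}). Raghavan [15], improving the theorem of Kelley and Meka [12], showed that $r_3(N)\le N\exp(-(\log N)^{1/6-o(1)})$, so that $w(k,3)\le\exp((\log k)^{6+o(1)})$. This argument uses only red progressions of difference $1$, and one might expect it to be wasteful.

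Brown, Landman and Robertson [4] proved that $w(k,3)>k^{2-o(1)}$ and asked for the true order of growth. Green [9] showed that the growth is superpolynomial, Hunter [11] obtained $k^{c\log k/\log\log k}$, and Cao [5] recently obtained $k^{c\log k}$ for a small constant $c$. (For recent progress on the diagonal numbers, see [8] and [14].) The last bound has the same shape as Behrend's bound [2],
\begin{equation}\label{behrend}
r_3(N)\ge N\,2^{-(C_0+o(1))\sqrt{\log_2N}},\qquad C_0=2\sqrt2 .
\end{equation}
The constant $C_0$ was lowered to $2.666\ldots$ by Elsholtz, Hunter, Proske and Sauermann [6], and to less than $2.60685$ by Elsholtz and Roth [7]. Green suggested that $w(k,3)\le k^{O(\log k)}$. By (\ref{trivial}), this is true if Behrend's bound has the correct shape. The constructions in [5, 9, 11] are built from Behrend's spheres, however, and say nothing about other progression-free sets. They leave open whether Green's bound is easier than the density problem, and whether (\ref{trivial}) loses a power of $k$.

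In this paper we prove a converse to (\ref{trivial}). Let $k_m(N)$ be the least $k$ with $w(k,m)>N$. Our main result, Theorem \ref{main}, is that for all $m\ge3$ and all large $N$,
\begin{equation}\label{mainineq}
\frac{N}{2r_m(N)}\ \le\ k_m(N)\ \le\ \frac{N}{r_m(N)}\,\exp\!\big(C(\log N\log\log N)^{4/9}\big).
\end{equation}
Thus any progression-free set, whatever its structure, can be converted into one that meets every progression not much longer than the reciprocal of the original density. What matters in (\ref{mainineq}) is that $4/9<1/2$. It gives the equivalence
\[
w(k,3)=k^{\Theta(\log k)}\quad\Longleftrightarrow\quad r_3(N)=Ne^{-\Theta(\sqrt{\log N})},
\]
and it shows that the leading constants on the two sides determine each other. Unconditionally, it gives $w(k,3)\ge k^{0.1471\log_2k}$, and any further gain in the leading constant is equivalent to a gain in (\ref{behrend}). We do not determine the order of $w(k,3)$. We show that, unless its growth is far faster than expected, this is the same problem as estimating $r_3(N)$.

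The main step is Theorem \ref{sep}. It provides about $\log N$ disjoint sets, each meeting every $K$-term progression in $[1,N]$, such that each $3$-term progression in their union stays inside one of them. We can then make independent random choices in the different sets. This use of separated pieces is Hunter's idea [11]. In [5, 9, 11] the pieces come from small, well-separated regions of a torus $\T^r$. There one needs $K\ge e^{cr}$ to reach the regions, and $K\ge N^{c/r}$ to keep progressions from stalling outside them, so $K\ge e^{c\sqrt{\log N}}$. We get below this threshold with a torus whose dimension is much larger than $\log K$. The construction combines a periodic form of Ruzsa's niveau sets [17] with a digraph that has no short cycles and in which every small set is dominated.

Section 2 contains the proof of (\ref{mainineq}) and the consequences just described. In Section 3 we compare $w(k,m)$ with the other functions studied in [4].

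Progressions of integers have nonzero difference, and logarithms are natural unless a base is shown. The letters $c$ and $C$ denote positive constants, absolute unless we say otherwise, which may change from one appearance to the next.

\section{Upper and Lower Bounds in Terms of $r_m(N)$}

We first fix the notation for the construction. Let $\rho$ be a sufficiently large integer, and put
\[
D=10^{18}\rho^2,\qquad z=\lceil\rho\log\rho\rceil,\qquad q=2^{160}\rho z,
\]
\[
\ell=\lceil10z^2\log z\rceil,\qquad K=\lceil e^{22q\ell}\rceil .
\]
Then $\log K=\Theta((\rho\log\rho)^4)$. We make no attempt to optimize the numerical constants.

Let $\T=\R/\Z$, let $\|\cdot\|$ denote distance to the nearest integer, and write $e(t)=e^{2\pi it}$. The Euclidean norm is $|\cdot|$. For $u\in\T^D$ put
\[
\|u\|_1=\sum_{i=1}^D\|u_i\|,\qquad \phi(u)=\frac1{1000\rho}\sum_{i=1}^D\sin(2\pi u_i).
\]
The function $\phi$ is odd, and
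\begin{equation}\label{lip}
|\phi(u)-\phi(v)|\le\frac{2\pi}{1000\rho}\,\|u-v\|_1 .
\end{equation}
Everything will be built from the two sets
\begin{align*}
A&=\{u\in\T^D:\ \|u\|_1\le2\rho\},\\
\Omega&=\{u\in\T^D:\ \|\phi(u)-\tfrac14\|\le\tfrac18\ \text{ and }\ \|\phi(2u)-\tfrac34\|\le\tfrac18\}.
\end{align*}
Let $A^\circ$ be defined like $A$ with $\rho$ in place of $2\rho$, and $\Omega^\circ$ like $\Omega$ with $\frac1{16}$ in place of $\frac18$. By (\ref{lip}), if $\|u-v\|_1\le1$, then $v\in A^\circ$ implies $u\in A$, and $v\in\Omega^\circ$ implies $u\in\Omega$.

Our first lemma rests on the observation behind Ruzsa's construction [17]: a sum of $D$ bounded terms fluctuates on the scale $\sqrt D$, and so is insensitive to perturbations much smaller than that.

\begin{lemma}\label{block}
Suppose $u,u',u''\in A\cup\Omega$ and $u+u''=2u'$. If one of the three points is in $A$, then none of them is in $\Omega$.
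\end{lemma}

\begin{pf}
By (\ref{lip}), adding $\pm v$ or $2v$, with $v\in A$, changes $\phi$ by less than $\frac1{30}$. In particular $|\phi|<\frac1{30}$ on $A$, so $A\cap\Omega=\emptyset$. Moreover, on $A\cup\Omega$ the value of $\phi$ modulo $1$ is at distance more than $\frac1{30}$ from the arc $J=[\frac58,\frac78]$.

Suppose first that $u'\in A$. If $u\in\Omega$, then $\phi(-u)\in J$ modulo $1$. Hence $u''=-u+2u'$ is not in $A\cup\Omega$, a contradiction. So $u\notin\Omega$, and likewise $u''\notin\Omega$.

Otherwise $u'\in\Omega$, and by symmetry we may assume $u\in A$. Then $\phi(2u')\in J$ modulo $1$, so $u''=2u'-u$ is not in $A\cup\Omega$. Thus this case cannot occur.
\end{pf}

If $V\subseteq\R^D$ is a subspace spanned by integer vectors, let $H_V$ be the image of $V^\perp$ in $\T^D$. This is a subtorus, and the characters trivial on it are those indexed by $V\cap\Z^D$. We give each coset of $H_V$ its uniform probability measure. The next lemma says that $A$ tolerates $\rho$ linear constraints, while $\Omega$ tolerates $\rho^2$. It is for the second statement that $\Omega$ was made periodic in $\phi$.

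\begin{lemma}\label{coset}
Let $V\subseteq\R^D$ be spanned by integer vectors.
\begin{enumerate}
\item[(i)] If $\dim V\le\rho$, then $A^\circ$ has measure at least $(2/D)^D$ in every coset of $H_V$.
\item[(ii)] If $\dim V\le\rho^2$, then $\Omega^\circ$ has measure at least $10^{-4}$ in every coset of $H_V$.
\end{enumerate}
\end{lemma}

\begin{pf}
Choose a set $I$ of $D-\dim V$ coordinates such that $V^\perp$ projects onto $\R^I$. If $y$ is uniform on a coset of $H_V$, then the $y_i$, $i\in I$, are independent and uniform on $\T$.

With probability at least $(2/D)^D$ we have $\|y_i\|\le1/D$ for all $i\in I$. If $\dim V\le\rho$, this gives $\|y\|_1\le1+\rho/2\le\rho$, which proves (i).

For (ii), put $F_j(u)=\sum_i\sin(2\pi ju_i)$ for $j=1,2$. Call $y$ {\it good} if
\[
\operatorname{dist}\big(\lambda_1\nabla F_1(y)+\lambda_2\nabla F_2(y),\,V\big)^2\ge D
\quad\text{whenever }\lambda_1^2+\lambda_2^2=1 .
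\]
We claim that $y$ is good with probability at least $\frac12$. The restrictions of the two gradients to $I$ are
\[
v_1=(2\pi\cos2\pi y_i)_{i\in I},\qquad v_2=(4\pi\cos4\pi y_i)_{i\in I}.
\]
Their $i$th entries are uncorrelated, with mean $0$ and variances $2\pi^2$ and $8\pi^2$. Since $|I|\ge(1-10^{-18})D$, the law of large numbers shows that, with probability $1-o(1)$, we have $|\lambda_1v_1+\lambda_2v_2|^2\ge19D$ for all unit vectors $\lambda$. Let $V_I\subseteq\R^I$ consist of the restrictions of the vectors in $V$, and let $\Pi$ be the orthogonal projection onto $V_I$. By independence,
\[
\mathbb E\big(|\Pi v_1|^2+|\Pi v_2|^2\big)=10\pi^2\dim V_I\le10^{-16}D .
\]
So $|\Pi v_1|^2+|\Pi v_2|^2\le D$ with probability at least $1-10^{-16}$. When both events hold, the squared distance from $\lambda_1v_1+\lambda_2v_2$ to $V_I$ is at least $18D$. Restricting to $I$ does not increase distances, so the claim follows.

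Now fix a good $y$. Let $G$ be a standard Gaussian vector in $V^\perp$, and let $\sigma=10^{-6}$, so that $1000\rho=\sigma\sqrt D$. For $j=1,2$ define $\Lambda_j$ and $\Theta_j$ by
\[
\phi\big(j(y+\sigma G)\big)=\phi(jy)+\Lambda_j(G)+\Theta_j(G),\qquad
\Lambda_j(G)=\frac{\langle\nabla F_j(y),G\rangle}{\sqrt D}.
\]
Since $y$ is good, the covariance matrix of the Gaussian pair $(\Lambda_1,\Lambda_2)$ is at least the identity. The pair is therefore distributed as a standard planar Gaussian plus an independent vector, and its density modulo $\Z^2$ is everywhere at least $e^{-1/4}/(2\pi)$. So it lies, modulo $\Z^2$, in any prescribed square of side $\frac1{16}$ with probability greater than $4\cdot10^{-4}$.

The Hessian of $F_j$ has operator norm at most $16\pi^2$, so $|\nabla\Theta_j(G)|\le16\pi^2\sigma|G|/\sqrt D$. The Gaussian Poincar\'e inequality, $\operatorname{Var}f(G)\le\mathbb E|\nabla f(G)|^2$ for continuously differentiable $f$ (see [3]), gives
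\[
\operatorname{Var}\Theta_j\le256\pi^4\sigma^2<3\cdot10^{-8}.
\]
By Chebyshev's inequality, both $\Theta_j$ are within $\frac1{32}$ of their means, except with probability less than $10^{-4}$. Take the square centered at
\[
\big(\tfrac14-\phi(y)-\mathbb E\Theta_1,\ \ \tfrac34-\phi(2y)-\mathbb E\Theta_2\big).
\]
We find that $y+\sigma G\in\Omega^\circ$ with probability at least $3\cdot10^{-4}$. Finally, if $y$ is uniform on the coset and $G$ is independent of $y$, then $y+\sigma G$ is also uniform on the coset. This proves (ii).
\end{pf}

We next pass from cosets to subsets of progressions. As in Green's work [9], the relevant quantity is the dimension spanned by the frequencies that fail to oscillate. For a finite nonempty set $T\subseteq\Z$, write $\widehat T(\omega)=|T|^{-1}\sum_{t\in T}e(t\omega)$. Let $\Xi=\Z^D\cap[-D^4,D^4]^D$, and note that $|\Xi|\le e^{D^2}$. For $\alpha\in\T^D$, call $\xi\in\Xi$ {\it resonant for $(T,\alpha)$} if
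\[
|\widehat T(\xi\cdot\alpha)|>e^{-2D^2}.
\]

\begin{lemma}\label{fourier}
Let $u,\alpha\in\T^D$. Suppose that $V$ is spanned by integer vectors and contains every $\xi$ that is resonant for $(T,\alpha)$.
\begin{enumerate}
\item[(i)] If $\dim V\le\rho$, then $u+t\alpha\in A$ for at least $D^{-D}|T|$ values of $t\in T$.
\item[(ii)] If $\dim V\le\rho^2$, then $u+t\alpha\in\Omega$ for at least $e^{-10}|T|$ values of $t\in T$.
\end{enumerate}
\end{lemma}

\begin{pf}
Let $S$ be $A$ or $\Omega$ as appropriate, and let $\mu$ be the lower bound for $S^\circ$ in Lemma \ref{coset}. Put $\tau=e^{-D^2}$ and $n=D^4$. The function
\[
\kappa(v)=\prod_{i=1}^D4^n\binom{2n}{n}^{-1}\cos^{2n}(\pi v_i)
\]
is a probability density on $\T^D$ with frequencies in $\Xi$. Let $Q$ be the cube of all $v$ with $\max_i\|v_i\|\le1/(2D)$. Since $\cos\pi t\le e^{-\pi^2t^2/2}$ for $|t|\le\frac12$, the mass of $\kappa$ outside $Q$ is at most $D(2n+1)e^{-\pi^2D^2/4}\le\tau$.

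Let $g=\kappa*1_{S^\circ+Q}$. Then $0\le g\le1$, and $g\ge1-\tau$ on $S^\circ$. Since $S^\circ+Q+Q\subseteq S$, we also have $g\le\tau$ outside $S$. The proportion of $t\in T$ with $u+t\alpha\in S$ is therefore at least
\[
\frac1{|T|}\sum_{t\in T}g(u+t\alpha)-\tau
=\sum_{\xi\in\Xi}\widehat g(\xi)\,e(\xi\cdot u)\,\widehat T(\xi\cdot\alpha)-\tau .
\]
The terms with $\xi\in V$ add up to the average, over $t\in T$, of the mean of $g$ on the coset $u+t\alpha+H_V$. This is at least $(1-\tau)\mu$. The other terms contribute at most $|\Xi|e^{-2D^2}\le\tau$ in absolute value. So the proportion is at least $\mu-3\tau$, which suffices in both cases.
\end{pf}

We shall work in a product of $q\ell$ copies of $\T^D$. Each point we use will lie in $A$ on a few of the factors and in $\Omega$ on most of the others. Two such points can fail to conflict, because each may be uncontrolled exactly where the other lies in $A$. The following digraph lets us avoid this, for three points at a time. Digraphs of large girth in which every small set is dominated were constructed by Anbalagan, Huang, Lovett, Norin, Vetta and Wu [1], using a theorem of Haight [10]. We need a good bound on the number of vertices, so we give a direct construction.

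\begin{lemma}\label{digraph}
There is a digraph $\mathcal H$ with at most $2^\ell$ vertices, each having a color in $[1,z^9]$, with the following properties.
\begin{enumerate}
\item[(i)] There is no directed cycle of length $1$, $2$ or $3$.
\item[(ii)] If $Z_1,Z_2$ are sets of vertices with $|Z_1|\le z^2$ and $|Z_2|\le z$, then every color class contains a vertex $h\notin Z_1$ such that $h\to h'$ for all $h'\in Z_2$.
\end{enumerate}
\end{lemma}

\begin{pf}
A vertex is a quadruple $h=(i,a,X,Y)$. Here $i\in[1,z^9]$ is its color, $a\in[1,4z^3]$ is its {\it name}, and $X,Y\subseteq[1,4z^3]$ satisfy $|X|\le z$ and $|Y|\le z^2$. There are at most $z^9(4z^3+1)^{1+z+z^2}\le2^\ell$ vertices. For $h'=(i',a',X',Y')$, put $h\to h'$ when
\[
a'\in X,\qquad X'\subseteq Y,\qquad a\notin X'\cup Y'.
\]
Suppose $h\to h'$. Then $a\notin X'$, which rules out $h'\to h$, and hence rules out loops too. If $h'\to h''\to h$, then $a\in X''\subseteq Y'$, which is also impossible. This proves (i).

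For (ii), let $X$ be the set of names of the vertices in $Z_2$, and let $Y$ be the union of their sets $X'$. Choose $a$ outside all their sets $X'\cup Y'$ and different from the name of every vertex in $Z_1$. At most $z(z+z^2)+z^2<4z^3$ values are excluded, so this is possible. Then $(i,a,X,Y)$ works for every $i$.
\end{pf}

We index the $q\ell$ factors by the elements of $[1,\ell]\times[1,q]$, which we call {\it cells}.

\begin{lemma}\label{homes}
One can assign to each vertex $h$ of $\mathcal H$ a set $W_h$ of $\ell$ cells so that the following hold.
\begin{enumerate}
\item[(i)] If $h\ne h'$, then $|W_h\cap W_{h'}|\le\ell/20$.
\item[(ii)] If $1\le j\le\rho z$ and $U$ is a set of fewer than $j\ell/5$ cells, then fewer than $j$ vertices $h$ satisfy $|W_h\cap U|\ge\ell/4$.
\end{enumerate}
\end{lemma}

\begin{pf}
Let $W_h$ contain one uniformly random cell from each of the $\ell$ columns $\{a\}\times[1,q]$, all choices being independent. Fix $j\le\rho z$ vertices and reveal their $j\ell$ cells one at a time. Each repeats an earlier cell with conditional probability at most $j/q\le2^{-160}$. So there are more than $j\ell/40$ repetitions with probability at most $2^{j\ell}2^{-4j\ell}$. There are at most $2^{j\ell}$ choices of the vertices, and $\sum_{j\ge1}2^{-2j\ell}<1$. We may therefore assume that the sets of any $j\le\rho z$ distinct vertices cover at least $\frac{39}{40}j\ell$ cells.

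Taking $j=2$ gives (i). If $j$ of the sets each have at least $\ell/4$ cells in $U$, then they cover at most $|U|+\frac34j\ell$ cells. Hence $|U|\ge\frac9{40}j\ell$, which gives (ii).
\end{pf}

Write the points of $\mathbb X=(\T^D)^{q\ell}$ as $x=(x_b)$, where $b$ runs over the cells. We say that $x$ has {\it type} $h$ if
\begin{enumerate}
\item[(a)] $x_b\in A$ for more than $2\ell/3$ cells $b\in W_h$, and
\item[(b)] for each vertex $h'\ne h$ with $h\not\to h'$, we have $x_b\in\Omega$ for more than $2\ell/3$ cells $b\in W_{h'}$.
\end{enumerate}

\begin{prop}\label{types}
Suppose that $x,x',x''\in\mathbb X$ have types $h,h',h''$ and that $x+x''=2x'$. Then $h=h'=h''$. In particular, no point has two types.
\end{prop}

\begin{pf}
By Lemma \ref{digraph}(i), some $h^*\in\{h,h',h''\}$ receives no arc from this set. Consider the three points, each with its given type. By (a), a point of type $h^*$ lies in $A$ on more than two thirds of $W_{h^*}$. By (b), a point of either other type lies in $\Omega$ on more than two thirds of $W_{h^*}$. Some cell $b$ belongs to all three of these subsets of $W_{h^*}$. Then $x_b,x'_b,x''_b$ lie in $A\cup\Omega$, and at least one lies in $A$. By Lemma \ref{block} none lies in $\Omega$, so all three types equal $h^*$. For the last statement, take $x=x'=x''$.
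\end{pf}

\begin{prop}\label{hit}
Let $x$ and $\alpha$ be independent and uniform on $\mathbb X$. With probability at least $1-\exp(-\rho^9(\log\rho)^8)$, for every $i\in[1,z^9]$ one of the points $x+t\alpha$, $0\le t<K$, has a type of color $i$.
\end{prop}

\begin{pf}
We sieve the values of $t$ one cell at a time. We do this for all vertices $h$ at once, and choose $h$ only at the end.

Number the cells $b=1,\dots,q\ell$, and let $T_0^h=\{0,\dots,K-1\}$ for every $h$. Suppose that the sets $T_{b-1}^h$ have been defined. Let $V_b$ be the span of all $\xi$ that are resonant for $(T_{b-1}^h,\alpha_b)$ for at least one $h$, and let $\delta_b=\dim V_b$. Put
\[
T_b^h=\begin{cases}
\{t\in T_{b-1}^h:\ x_b+t\alpha_b\in A\}&\text{if }b\in W_h\text{ and }\delta_b\le\rho,\\
\{t\in T_{b-1}^h:\ x_b+t\alpha_b\in\Omega\}&\text{if }b\notin W_h\text{ and }\delta_b\le\rho^2,\\
T_{b-1}^h&\text{otherwise.}
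\end{cases}
\]
For each $h$ the first case occurs at most $\ell$ times. Since $D\log D\le q$, Lemma \ref{fourier} shows that, for every $x$ and $\alpha$ and all $b$ and $h$,
\begin{equation}\label{large}
|T_b^h|\ge K\,D^{-D\ell}e^{-10q\ell}\ge Ke^{-11q\ell}\ge K^{1/2}.
\end{equation}

We now show that $\sum_b\delta_b$ is very unlikely to be large. Condition on the coordinates of $x$ and $\alpha$ in the cells before $b$. This fixes all the sets $T_{b-1}^h$ and leaves $\alpha_b$ uniform. By Parseval's identity, $\int_\T|\widehat T|^2=1/|T|$. So, by (\ref{large}), the set of $\omega\in\T$ such that $|\widehat{T_{b-1}^h}(\omega)|>e^{-2D^2}$ for some $h$ has measure at most $2^\ell e^{4D^2}K^{-1/2}$.

If $\delta_b\ge j$, there are linearly independent $\xi_1,\dots,\xi_j\in\Xi$ with each $\xi_i\cdot\alpha_b$ in that set. For any fixed linearly independent integer vectors, $(\xi_1\cdot\alpha_b,\dots,\xi_j\cdot\alpha_b)$ is uniform on $\T^j$. Hence the conditional probability that $\delta_b\ge j$ is at most
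\[
\big(2^\ell e^{5D^2}K^{-1/2}\big)^j\le K^{-j/3},
\]
where we used $\ell+D^2=o(\log K)$. The conditional expectation of $K^{\delta_b/4}$ is therefore at most $\sum_{j\ge0}K^{-j/12}\le2$. Applying this to each cell in turn, and then using Markov's inequality, we get
\begin{align*}
\Pr\Big(\sum_b\delta_b\ge\tfrac15\rho^2z\ell\Big)&\le2^{q\ell}K^{-\rho^2z\ell/20}\\
&\le\exp(-\rho^2zq\ell^2)\le\exp\big(-\rho^9(\log\rho)^8\big).
\end{align*}

It remains to show that the conclusion holds when $\sum_b\delta_b<\frac15\rho^2z\ell$. For $\nu=1,2$ let
\[
U_\nu=\{b:\delta_b>\rho^\nu\},\qquad Z_\nu=\{h:|W_h\cap U_\nu|\ge\ell/4\}.
\]
Then $|U_1|<\rho z\ell/5$ and $|U_2|<z\ell/5$. Lemma \ref{homes}(ii) gives $|Z_1|<\rho z\le z^2$ and $|Z_2|<z$. Given a color $i$, take a vertex $h$ of that color as in Lemma \ref{digraph}(ii). By (\ref{large}) we may pick $t\in T^h_{q\ell}$. We check that $y=x+t\alpha$ has type $h$.

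We have $y_b\in A$ for all $b\in W_h\setminus U_1$. Since $h\notin Z_1$, there are more than $3\ell/4$ such cells, so (a) holds. If $h'\ne h$ and $h\not\to h'$, then $h'\notin Z_2$. We have $y_b\in\Omega$ for all $b\in W_{h'}\setminus(U_2\cup W_h)$, and by Lemma \ref{homes}(i) there are more than $\ell-\ell/4-\ell/20>2\ell/3$ such cells. So (b) holds as well.
\end{pf}

We can now return to the integers.

\begin{thm}\label{sep}
Let $N$ be sufficiently large and let $R=\lceil3\log N\rceil$. There are an integer $K\le\exp(C(\log N\log\log N)^{4/9})$ and disjoint sets $S_1,\dots,S_R\subseteq[1,N]$ such that
\begin{enumerate}
\item[(i)] every $3$-term progression in $S_1\cup\dots\cup S_R$ lies in a single $S_i$, and
\item[(ii)] every $K$-term progression in $[1,N]$ meets every $S_i$.
\end{enumerate}
\end{thm}

\begin{pf}
Let $\rho$ be the least positive integer with $\rho^9(\log\rho)^8\ge3\log N$, and define the other parameters as above. Then $R\le z^9$. Also $(\rho\log\rho)^9=\Theta(\log N\log\log N)$, so $K$ satisfies the stated bound.

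Choose $\theta,\psi\in\mathbb X$ independently and uniformly. Let $S_i$ be the set of $n\in[1,N]$ such that $\psi+n\theta$ has a type of color $i$. By Proposition \ref{types}, these sets are disjoint and satisfy (i). For a progression with first term $n$ and difference $d\ne0$, the pair $(\psi+n\theta,\,d\theta)$ is uniform on $\mathbb X^2$. By Proposition \ref{hit}, a given $K$-term progression misses some $S_i$ with probability at most $N^{-3}$. There are at most $N^2$ such progressions, so (ii) holds for some $\theta$ and $\psi$.
\end{pf}

To obtain the main theorem, we intersect each $S_i$ with its own random copy of a largest progression-free set.

\begin{thm}\label{main}
There are absolute constants $C$ and $N_0$ such that, for all $m\ge3$ and $N\ge N_0$,
\[
\frac{N}{2r_m(N)}\ \le\ k_m(N)\ \le\ \frac{N}{r_m(N)}\,\exp\!\big(C(\log N\log\log N)^{4/9}\big).
\]
\end{thm}

\begin{pf}
Write $r=r_m(N)$. By (\ref{trivial}), $k_m(N)>N/(r+1)\ge N/(2r)$.

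For the upper bound, take $K$ and $S_1,\dots,S_R$ from Theorem \ref{sep}, and put $k=K\lceil8N/r\rceil\le9KN/r$. It suffices to show that $w(k,m)>N$. Let $\Gamma\subseteq[1,N]$ be a set of size $r$ with no $m$-term progression. Choose a prime $p$ with $2N<p\le4N$, and regard $\Gamma$ as a set of residues modulo $p$. For $1\le i\le R$, choose residues $a_i\ne0$ and $b_i$ uniformly and independently. Define
\[
B=\bigcup_{i=1}^R\{n\in S_i:\ a_in+b_i\in\Gamma\pmod p\}.
\]

Suppose that $B$ contains an $m$-term progression. Applying Theorem \ref{sep}(i) to consecutive triples, we see that the whole progression lies in one $S_i$. Its image under $n\mapsto a_in+b_i$ is a sequence of distinct elements $\gamma_1,\dots,\gamma_m$ of $\Gamma$ with $\gamma_{j-1}+\gamma_{j+1}\equiv2\gamma_j\pmod p$. Since $p>2N$, these congruences are equalities, contrary to the choice of $\Gamma$. So $B$ never contains an $m$-term progression.

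Now let $\mathcal P$ be a $k$-term progression in $[1,N]$. It splits into $\lceil8N/r\rceil$ progressions of length $K$, so $|\mathcal P\cap S_i|\ge8N/r$ for each $i$. The random variable $X_i=|\mathcal P\cap S_i\cap B|$ therefore has mean at least $(8N/r)(r/p)\ge2$. Two distinct elements of $S_i$ both lie in $B$ with probability
\[
\frac{r(r-1)}{p(p-1)}\le\Big(\frac rp\Big)^2,
\]
so $\operatorname{Var}X_i\le\mathbb EX_i$. By Chebyshev's inequality, $\Pr(X_i=0)\le\frac12$. The $X_i$ are independent, so $\mathcal P$ misses $B$ with probability at most $2^{-R}<N^{-2}$.

Hence some choice of $B$ meets every $k$-term progression in $[1,N]$. Coloring $B$ blue and its complement red shows that $w(k,m)>N$.
\end{pf}

Inverting this estimate lets us translate bounds in both directions.

\begin{cor}\label{dict}
Fix $m\ge3$, $\beta>4/9$ and $b>0$.
\begin{enumerate}
\item[(i)] We have $r_m(N)\ge N\exp(-(b+o(1))(\log N)^\beta)$ as $N\to\infty$ if and only if $\log w(k,m)\ge(1-o(1))(b^{-1}\log k)^{1/\beta}$ as $k\to\infty$.
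\item[(ii)] We have $r_m(N)\le N\exp(-(b-o(1))(\log N)^\beta)$ as $N\to\infty$ if and only if $\log w(k,m)\le(1+o(1))(b^{-1}\log k)^{1/\beta}$ as $k\to\infty$.
\end{enumerate}
\end{cor}

\begin{pf}
Theorem \ref{main} gives $\log k_m(N)=\log(N/r_m(N))+o((\log N)^\beta)$. So the first condition in (i) says that, for each $b'>b$, we have $\log k_m(N)\le b'(\log N)^\beta$ for all large $N$. Recall that $w(k,m)>N$ exactly when $k\ge k_m(N)$. Taking $N=\lfloor\exp((\log k/b')^{1/\beta})\rfloor$ shows that the first condition implies the second. Taking $k=\lfloor\exp(b'(\log N)^\beta)\rfloor$ gives the converse. Part (ii) is proved in the same way with $0<b'<b$, since $w(k,m)\le N$ exactly when $k<k_m(N)$.
\end{pf}

The case $\beta=\frac12$ of (ii) identifies Green's suggested bound with the sharpness of Behrend's construction.

\begin{cor}
The following are equivalent.
\begin{enumerate}
\item[(i)] There is a constant $C$ such that $w(k,3)\le k^{C\log k}$ for all large $k$.
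\item[(ii)] There is a constant $c>0$ such that $r_3(N)\le Ne^{-c\sqrt{\log N}}$ for all large $N$.
\end{enumerate}
The same holds with $4$ in place of $3$.
\end{cor}

The case $\beta=\frac12$ of Corollary \ref{dict}(i) gives the first sentence of the next result. The second follows because (\ref{behrend}) holds with $C_0=2.60685$, by [7].

\begin{cor}
If the inequality in (\ref{behrend}) holds with a constant $C_0>0$, then
\[
w(k,3)\ge k^{(C_0^{-2}-o(1))\log_2k}.
\]
In particular, $w(k,3)\ge k^{0.1471\log_2k}$ for all sufficiently large $k$.
\end{cor}

\noindent{\it Remark.} For $m\ge5$, Rankin's construction [16] gives $r_m(N)\ge N\exp(-C(\log N)^{1/3})$. The exponential factor in Theorem \ref{main} is then larger than $N/r_m(N)$, and the theorem does not determine $\log k_m(N)$ in terms of $r_m(N)$. Its main use is for $m=3$ and $m=4$.

\section{Consequences for the Related Functions}

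Brown, Landman and Robertson [4] compared $w(m,s)=w(s,m)$ with five other functions. Each is the least $n$ with the property listed.

\medskip
\noindent ${\bf w(m;s)}$: every $s$-coloring of $[1,n]$ has a monochromatic $m$-term progression.

\noindent ${\bf w_1(m,s)}$: every subset of $[1,n]$ contains an $m$-term progression or omits $s$ consecutive elements of $[1,n]$.

\noindent ${\bf G(m,s)}$: every increasing sequence of $n$ integers with gaps at most $s$ contains an $m$-term progression.

\noindent ${\bf M(m,s)}$: every set with one element from each of $n$ consecutive blocks of $s$ integers contains an $m$-term progression.

\noindent ${\bf w^*(m;s)}$: for every map $[1,n]\to[1,s]$ there is an $m$-term progression along which the values are constant or form a progression.

\medskip
The inequalities of Nathanson [13] and of [4, Section 3] include
\[
w(m,s)\le w_1(m,s)\le\min\{sG(m,s),\ sM(m,s),\ w(m;s)+s\},
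\]
\[
G(m,s)\le w(m;s),\qquad M(m,s)\le w^*(m;s)\le w(m;s).
\]
Thus, if $F(s)$ is any one of the six functions, then
\begin{equation}\label{chain}
\frac{w(m,s)}s\le F(s)\le w(m;s)+s .
\end{equation}
Theorem \ref{main} supplies an inequality that runs from the top of this chain back to the bottom.

\begin{prop}\label{loop}
For each $\varepsilon\in(0,1)$ there is $c=c(\varepsilon)>0$ such that, for all sufficiently large $s$ and all $m\ge3$,
\[
w(m,s)\ge\min\left\{w\big(m;\lfloor s^{1-\varepsilon}\rfloor\big),\ \exp\Big(\frac{c(\log s)^{9/4}}{\log\log s}\Big)\right\}.
\]
\end{prop}

\begin{pf}
Let $N$ be the largest integer smaller than the minimum. Since $w(m;t)>t$, we have $N\ge N_0$ for large $s$. The interval $[1,N]$ is a union of at most $s^{1-\varepsilon}$ sets with no $m$-term progression, so $N/r_m(N)\le s^{1-\varepsilon}$. If $c\le1$, then
\[
\log N\log\log N\le\tfrac94c(\log s)^{9/4}.
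\]
So for small enough $c$ the exponential factor in Theorem \ref{main} is at most $s^\varepsilon$. Hence $k_m(N)\le s$, that is, $w(m,s)\ge N+1$.
\end{pf}

\begin{cor}
Fix $m\ge3$ and $1<\gamma<9/4$. The values in $[0,\infty]$ of
\[
\liminf_{s\to\infty}\frac{\log F(s)}{(\log s)^\gamma}
\qquad\text{and}\qquad
\limsup_{s\to\infty}\frac{\log F(s)}{(\log s)^\gamma}
\]
do not depend on which of the six functions $F$ is chosen.
\end{cor}

\begin{pf}
By (\ref{chain}), each limit lies between its values for $w(m,s)$ and for $w(m;s)$. In Proposition \ref{loop}, the logarithm of the second term of the minimum grows faster than $(\log s)^\gamma$, and $\lfloor s^{1-\varepsilon}\rfloor$ takes every large integer value. So each limit for $w(m,s)$ is at least $(1-\varepsilon)^\gamma$ times the same limit for $w(m;s)$. Now let $\varepsilon\to0$.
\end{pf}

In particular, if one of the six functions is $s^{(a+o(1))\log s}$ for $m=3$, then all of them are, with the same constant $a$.

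We close with the statement that remains open. By Theorem \ref{main}, it would follow from any bound $r_3(N)\le N\exp(-(\log N)^\beta)$ with $\beta>4/9$.

\medskip
\noindent{\bf Conjecture.} As $N\to\infty$, we have $k_3(N)=(N/r_3(N))^{1+o(1)}$.

\vskip20pt
\noindent{\bf References}

\footnotesize
\begin{enumerate}
\item Y. Anbalagan, H. Huang, S. Lovett, S. Norin, A. Vetta, and H. Wu, Large supports are required for well-supported Nash equilibria, {\it Proceedings of APPROX} (2015); {\tt arXiv:1504.03602}.

\item F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, {\it Proc. Nat. Acad. Sci. USA} {\bf 32} (1946), 331--332.

\item S. Boucheron, G. Lugosi, and P. Massart, {\it Concentration Inequalities}, Oxford University Press, 2013, Chapter 3.

\item T. Brown, B. M. Landman, and A. Robertson, Bounds on van der Waerden numbers and some related functions, arXiv version of June 2007; see also {\it J. Combin. Theory Ser. A} {\bf 115} (2008), 1304--1309.

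\item H. Cao, An improved lower bound for the van der Waerden number $w(3,k)$, preprint: {\tt arXiv:2609.31798}.

\item C. Elsholtz, Z. Hunter, L. Proske, and L. Sauermann, Improving Behrend's construction: sets without arithmetic progressions in integers and over finite fields, preprint: {\tt arXiv:2406.12290}.

\item C. Elsholtz and A. Roth, A tower of reducible sets and new lower bounds for three-term progression-free sets in $\mathbb F_p^n$ and in the integers, preprint: {\tt arXiv:2611.40206}.

\item J. Fox and Z. Hunter, Three-color van der Waerden numbers grow super-exponentially, preprint: {\tt arXiv:2606.02541}.

\item B. Green, New lower bounds for van der Waerden numbers, {\it Forum Math. Pi} {\bf 10} (2022), e18.

\item J. A. Haight, Difference covers which have small $k$-sums for any $k$, {\it Mathematika} {\bf 20} (1973), 109--118.

\item Z. Hunter, Improved lower bounds for van der Waerden numbers, {\it Combinatorica} {\bf 42} (2022); {\tt arXiv:2111.01099}.

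\item Z. Kelley and R. Meka, Strong bounds for 3-progressions, preprint: {\tt arXiv:2302.05537}.

\item M. Nathanson, Arithmetic progressions contained in sequences with bounded gaps, {\it Canad. Math. Bull.} {\bf 23} (1980), 491--493.

\item OpenAI, Quantitative superexponential bounds for van der Waerden numbers, preprint (2026), {\tt github.com/openai/math}.

\item R. Raghavan, Improved bounds for 3-progressions, preprint: {\tt arXiv:2603.27045}.

\item R. A. Rankin, Sets of integers containing not more than a given number of terms in arithmetical progression, {\it Proc. Roy. Soc. Edinburgh Sect. A} {\bf 65} (1960/1961), 332--344.

\item I. Z. Ruzsa, Arithmetic progressions in sumsets, {\it Acta Arith.} {\bf 60} (1991), 191--202.

\item B. L. van der Waerden, Beweis einer Baudetschen Vermutung, {\it Nieuw Archief voor Wiskunde} {\bf 15} (1927), 212--216.
\end{enumerate}

\end{document}
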